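\documentclass[aps,preprint,amsmath,amssymb]{revtex4}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dG}{d\Gamma}
\newcommand{\re}{\mathop{\rm Re}}

\begin{document}

\title{Absence of a self-localization transition for an impurity
in a Bose-Einstein condensate}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the Bogoliubov-Fr\"ohlich Hamiltonian of a mobile impurity in a
three-dimensional condensate, with no infrared or ultraviolet cutoff. For every
mass ratio and every nonzero coupling, we prove that the exact ground state
energy and quasiparticle weight are real analytic in the coupling constant and
the total momentum wherever the dressed impurity strictly satisfies Landau's
criterion. In particular, the impurity at rest has no self-localization
transition. Its effective mass exists, is finite and is analytic in the
coupling, and its correlation function tends to a positive constant at large
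distance. We also show that the critical momentum exceeds its bare value and
diverges at strong coupling.
\end{abstract}

\maketitle

\section{Introduction}

A foreign atom placed in a Bose-Einstein condensate (BEC) deforms the gas around
it and moves together with this deformation. The simplest quantum model of the
resulting Bose polaron couples the atom linearly to the Bogoliubov excitations.
It resembles the Fr\"ohlich model of an electron in a polar crystal, but its
excitations are gapless and its ultraviolet behavior is more singular.

A long-standing question is whether the impurity traps itself once the coupling
is strong enough. Mean-field theory predicts a threshold for such
self-localization \cite{CT,KB}. Novikov and Ovchinnikov \cite{NO} and Tempere
{\it et al.}~\cite{Tempere} examined the question with Feynman's variational
method \cite{Feynman}. The calculation of Ref.~\cite{NO} gives an energy that
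turns negative at a critical coupling and a correlation function with a finite
localization radius. Later renormalization group and Monte Carlo studies
\cite{Grusdt,Vlietinck} found energies well below the variational ones and
pointed to a smooth crossover.

Rigorous work has not decided between a crossover and a transition. Lampart
\cite{L} constructed the Hamiltonian without ultraviolet cutoff and left open
whether it has a finite effective mass. Hinrichs and Lampart \cite{HL} proved
that it has a ground state at every coupling if the total momentum is below
$Mc$, the impurity mass times the speed of sound. They noted that numerical
results suggest a critical momentum that diverges with the coupling. For optical
phonons, analyticity at all couplings follows from the spectral gap
\cite{Frohlich,GL}, and localization is excluded in Ref.~\cite{LMM}. For gapless
bosons, the analyticity theorems known to us \cite{AH,FFS,BDH} require both weak
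coupling and an ultraviolet cutoff. The recent all-coupling results of Polzer
\cite{Polzer} assume a decaying, completely monotone form factor, which excludes
the Bose polaron.

In this paper we prove analyticity at every nonzero coupling with both cutoffs
removed, throughout the region where Landau's criterion holds strictly. Three
observations make this possible. First, a change of the coupling is equivalent
by scaling to a change of the speed of sound, and the latter is a regular
perturbation in the ultraviolet. Second, a small infrared cutoff $\sigma$ opens
a gap of order $\sigma$ at any coupling, uniformly in the ultraviolet cutoff.
Third, the modes below $\sigma$ are weakly coupled relative to this gap. We then
obtain bounds on the effective mass and the critical momentum that settle the
two questions from Refs.~\cite{L,HL} mentioned above. We also find the
strong-coupling form of the energy and the large-distance limit of the
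correlation function.

The soft modes are restored one momentum shell at a time. This method is due to
Pizzo \cite{Pizzo} and was applied to analyticity at weak coupling in
Ref.~\cite{BDH}. The positivity properties and pull-through formulas that we use
go back to Gross \cite{Gross} and J.~Fr\"ohlich \cite{Frohlich}.

We use units with $\hbar=M=1$, so that the boson mass $m_B$ is the mass ratio.
It is arbitrary and fixed.

\section{Model Hamiltonian and formulation of the problem}
\label{model}

The dispersion of the excitations and the form factor are
\begin{equation}
\omega(k)=|k|\sqrt{c^2+\xi^2k^2},\qquad v(k)=\frac{g|k|}{\sqrt{\omega(k)}},
\qquad \xi=\frac{1}{2m_B},
\end{equation}
with $g,c>0$. On the Fock space with vacuum $\Omega$ we write
$\dG(f)=\int f(k)a_k^*a_k\,dk$, $\phi(f)=\int f(k)(a_k+a_k^*)\,dk$ and
$P_f=\dG(k)$. At total momentum $P$ and ultraviolet cutoff $\Lambda$ the
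Hamiltonian is
\begin{equation}
\label{ham}
H_\Lambda(P)=\tfrac12(P-P_f)^2+\dG(\omega)-\phi(v1_{|k|<\Lambda}).
\end{equation}
The sign of the last term is a convention. The bottom of the spectrum is denoted
by $E_\Lambda(P)$. The strength of the interaction is measured by
\begin{equation}
B=\int\frac{v^2}{\omega^2}\,dk=\frac{4\pi g^2}{c\,\xi^2}=\alpha(1+m_B)^2 .
\end{equation}
Here $\alpha=4a^2n/(m_Bc)$, with $a$ the scattering length and $n$ the density,
is the coupling parameter of Ref.~\cite{NO} (printed there with $a$ in place of
$a^2$).

Put $D_k=k^2/2+\omega(k)$ and $D=D_k+D_l$. The perturbative energies of second
and fourth order are
\begin{align}
\Sigma^{(1)}_\Lambda&=-\int_{|k|<\Lambda}\frac{v(k)^2}{D_k}\,dk,\nonumber\\
\Sigma^{(2)}_\Lambda&=\iint_{|k|,|l|<\Lambda}v(k)^2v(l)^2
\left[\frac{1}{D_k^2D_l}-\frac{1}{D_k^2(D+k\cdot l)}
-\frac{1}{D_kD_l(D+k\cdot l)}\right]dk\,dl ,
\end{align}
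and $\Sigma_\Lambda$ is their sum. We take the following result from
Ref.~\cite{L}, in the form given in Secs.~2 and 3 of Ref.~\cite{HL}.
{\it For all $g,c,P$, the operators $H_\Lambda(P)-\Sigma_\Lambda$ converge in
the norm resolvent sense as $\Lambda\to\infty$ to a self-adjoint operator $H(P)$
that is bounded below, and $E_\Lambda(P)-\Sigma_\Lambda$ converges to
$E(P)=\inf{\rm spec}\,H(P)$.} No other information on $H(P)$ will be needed.

The dilation $k\to\ell k$ fixes $\Omega$ and maps $H_\Lambda(g,c,P)$ to
$\ell^2H_{\Lambda/\ell}(g/\sqrt\ell,c/\ell,P/\ell)$. The counterterm scales in
the same way, so we have the unitary equivalence
\begin{equation}
\label{scaling}
H(g,c,P)\simeq\ell^2H(g/\sqrt\ell,\,c/\ell,\,P/\ell).
\end{equation}
To make use of it we need the dependence of $\Sigma_\Lambda$ on $c$. At large
$k$, the function $v^2/D_k$ differs from its value at $c=0$ by $O(k^{-4})$.
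Hence, by scaling,
$\Sigma^{(1)}_\Lambda(c)-\Sigma^{(1)}_\Lambda(0)\to\nu_1g^2c$ with a constant
$\nu_1$. Symmetrizing under $k\leftrightarrow l$ and then under $l\to-l$ gives
\begin{equation}
\Sigma^{(2)}_\Lambda=-\frac12\iint_{|k|,|l|<\Lambda}
\frac{v(k)^2v(l)^2\,D\,(k\cdot l)^2}{D_k^2D_l^2\,[D^2-(k\cdot l)^2]}\,dk\,dl .
\end{equation}
This is $g^4$ times a function of $\Lambda/c$. Since
$|k\cdot l|\le D/(1+2\xi)$, the integrand is at most
${\rm const}\cdot g^4/[k^2l^2(k^2+l^2)]$, uniformly in $c\ge0$. The derivative
$\Lambda\partial_\Lambda\Sigma^{(2)}_\Lambda$ is an integral over $|k|=\Lambda$,
$|l|<\Lambda$. After rescaling the momenta by $\Lambda$, dominated convergence
shows that it tends to $-\nu_2g^4$ with $\nu_2>0$. This is the logarithmic
divergence of Refs.~\cite{Grusdt,L}. Therefore
\begin{equation}
\label{counter}
\lim_{\Lambda\to\infty}[\Sigma_\Lambda(c)-\Sigma_\Lambda(c')]
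=\nu_1g^2(c-c')+\nu_2g^4\ln(c/c').
\end{equation}

Landau's criterion for the dressed impurity involves the velocity
\begin{equation}
V(P)=\sup_{q\ne0}\frac{E(P)-E(P-q)}{|q|}.
\end{equation}
We call a point $(g,c,P)$ {\it subsonic} if $V(P)<c$. Every point with $|P|<c$
is subsonic, by Eq.~(\ref{velocity}) below. Our aim is to prove the following
statement.

\medskip
\noindent{\bf Theorem.} {\it The subsonic points form an open set. On this set
$E(P)$ is a simple eigenvalue of $H(P)$, and its normalized eigenvector $\psi$
has weight $Z=|\langle\Omega,\psi\rangle|^2>0$. The functions $E$ and $Z$ are
jointly real analytic in $(g,c,P)$ there, and all derivatives of
$E_\Lambda-\Sigma_\Lambda$ with respect to $P$ converge to those of $E$.}
\medskip

The proof is completed in Sec.~\ref{uv}.

\section{Path integral estimates}
\label{path}

For $0\le\sigma<\Lambda<\infty$, let $h(p)$ be the operator (\ref{ham}) built
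from the modes $|k|>\sigma$ only, and let $\cE(p)$ be the bottom of its
spectrum. Constants denoted by $C$ never depend on $\sigma$ or $\Lambda$.

Eliminating the field gives Feynman's formula \cite{Feynman,DS}
\begin{gather}
\label{fk}
\langle\Omega,e^{-Th(p)}\Omega\rangle
=\mathbb{E}\big[e^{ip\cdot X_T+S_T}\big],\\
S_T=\iint_{0<s<t<T}ds\,dt\int_{\sigma<|k|<\Lambda}
v^2e^{-\omega(t-s)}\cos\big(k\cdot(X_t-X_s)\big)\,dk,\nonumber
\end{gather}
where $X$ is Brownian motion started at the origin. Write
$Y_T=\mathbb{E}\,e^{S_T}$. In the Schr\"odinger representation of the field,
where $\Omega=1$, one has Gross's inequality
$|e^{-Th(p)}F|\le e^{-Th(0)}|F|$ \cite{Gross}. Applied to the dense set of
bounded $F$, it gives
\begin{equation}
\label{gross}
\cE(p)\ge\cE(0)=-\lim_{T\to\infty}T^{-1}\ln Y_T .
\end{equation}

The part of $S_{2T}$ with $s<T<t$ is at most $B$. Independence of the Brownian
increments then gives $Y_{2T}\le e^BY_T^2$. The unit vectors
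$\psi_T=Y_{2T}^{-1/2}e^{-Th(0)}\Omega$ therefore satisfy
$|\langle\Omega,\psi_T\rangle|^2\ge e^{-B}$. They are even under $k\to-k$, so
$\langle\psi_T,h(p)\psi_T\rangle\to\cE(0)+p^2/2$. Also, $\cE(p)-p^2/2$ is an
infimum of affine functions. Thus
\begin{equation}
\label{concave}
\cE(0)\le\cE(p)\le\cE(0)+p^2/2,\qquad \cE(p)-p^2/2\ \text{ is concave}.
\end{equation}
The same properties hold for $E_\Lambda$ and $E$. For a positive operator $A$ we
have $\langle\Omega,A^{-1}\Omega\rangle\langle\psi_T,A\psi_T\rangle\ge
|\langle\Omega,\psi_T\rangle|^2$, which yields
\begin{equation}
\label{vac}
\langle\Omega,(h(p)-\cE(0)+\mu)^{-1}\Omega\rangle\ge\frac{e^{-B}}{\mu+p^2/2},
\qquad\mu>0 .
\end{equation}

Next, let $\eta=\frac12\min(\omega,1)$ and let $e$ be a unit vector. For all
real $p$,
\begin{equation}
\label{forms}
e\cdot(p-P_f)\le h(p)-\cE(0)+\tfrac12,\qquad \dG(\eta)\le h(p)-\cE(0)+B .
\end{equation}
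The first inequality is a rearrangement of $h(p-e)\ge\cE(0)$. For the second,
apply (\ref{fk}) and (\ref{gross}) to the model with dispersion $\omega-\eta$
and unchanged $v$. This replacement increases $S_T$ by at most
$T\int v^2[(\omega-\eta)^{-1}-\omega^{-1}]\,dk\le TB$.

We also need a consequence of concavity, which is a variant of an argument in
Refs.~\cite{LMS,HL}. If $F(p)-p^2/2$ is concave, then
\begin{multline}
\label{upgrade}
F(P-q)\ge F(P)-\theta|q|-\epsilon\quad\text{for all }q\\
\Longrightarrow\quad
F(P-q)\ge F(P)-(\theta+\sqrt{2\epsilon})|q|\quad\text{for all }q .
\end{multline}
Indeed, let $f(t)=[F(P-te)-F(P)]/t$ and $t_0=\sqrt{2\epsilon}$. For $t\ge t_0$
the hypothesis gives $f(t)\ge-\theta-t_0/2$. The function $f(t)-t/2$ is
nonincreasing, so $f(t)\ge-\theta-t_0$ for $t<t_0$. Taking $F=E$, $\theta=0$ and
$\epsilon=E(P)-E(0)$, we find
\begin{equation}
\label{velocity}
V(P)\le\sqrt{2[E(P)-E(0)]}\le|P| .
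\end{equation}

\section{Spectral gap at a small infrared cutoff}
\label{gap}

Fix a subsonic point $(g,c,P_0)$. We first transfer Landau's criterion to the
model with cutoffs. We claim that there is $\theta\in(0,c)$ such that, for all
small $\sigma$ and all large $\Lambda$,
\begin{equation}
\label{landau}
\cE(P_0-q)\ge\cE(P_0)-\theta|q|\qquad\text{for all }q .
\end{equation}

Choose positive numbers $V(P_0)<V_1<V_2<\theta<c$. By concavity,
$E_\Lambda-\Sigma_\Lambda\to E$ locally uniformly in $P$. For
$|q|\ge P_0^2/(2V_1)$, Eq.~(\ref{concave}) gives
$E_\Lambda(P_0-q)\ge E_\Lambda(P_0)-V_1|q|$. So the hypothesis of
(\ref{upgrade}) holds for $E_\Lambda$ with slope $V_1$ and $\epsilon\to0$, and
for large $\Lambda$
\begin{equation}
\label{landauL}
E_\Lambda(P_0-q)\ge E_\Lambda(P_0)-V_2|q|\qquad\text{for all }q .
\end{equation}
Trial states without modes below $\sigma$ show that $\cE\ge E_\Lambda$. For a
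converse, let $Q$ and $H_s$ be the momentum and energy of those modes. Since
$\int_{|k|<\sigma}v^2\omega^{-1}dk\le C\sigma^3$, completing a square gives
\begin{equation}
\label{soft}
H_\Lambda(P_0)=h(P_0-Q)+H_s-\phi(v1_{|k|<\sigma})
\ge h(P_0-Q)+\frac\theta cH_s-C\sigma^3 .
\end{equation}
Because $H_s\ge c|Q|$, there is a vector $q_*$ with
$E_\Lambda(P_0)\ge\cE(P_0-q_*)+\theta|q_*|-C\sigma^3$. Combining this with
$\cE\ge E_\Lambda$ and (\ref{landauL}) gives $|q_*|\le C\sigma^3$. By
(\ref{concave}), $\cE$ is locally Lipschitz uniformly in the cutoffs, so
$\cE(P_0)\le E_\Lambda(P_0)+C\sigma^3$. It follows that
$\cE(P_0-q)\ge\cE(P_0)-V_2|q|-C\sigma^3$, and (\ref{upgrade}) proves
(\ref{landau}).

Now let $\sigma>0$ and put
\begin{equation}
\kappa=(c-\theta)/4,\qquad A=h(P_0)-\cE(P_0).
\end{equation}
Let $\mathcal L$ be the spectral subspace of $A$ for the interval
$[0,2\kappa\sigma]$. It is not zero. We shall show that no unit vector in
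$\mathcal L$ is orthogonal to $\Omega$.

For ${\bf k}=(k_1,\dots,k_n)$ write $a_{\bf k}=a_{k_1}\cdots a_{k_n}$, and let
${\bf k}\setminus i$ be the list without $k_i$. A vector $\chi$ is represented
by the function $\chi({\bf k})=\langle\Omega,a_{\bf k}\chi\rangle$, which is
square integrable for the measure $\sum_nd{\bf k}/n!$. The Dyson series of
$e^{-th(p)}$ has nonnegative kernels in this representation. Hence the resolvent
of $h(p)$ at any energy below $\cE(p)$ preserves nonnegative functions
\cite{Frohlich}. Commuting $a_{\bf k}$ through $A$ gives the pull-through
formula
\begin{gather}
\label{pull}
L_{\bf k}\,a_{\bf k}\chi=a_{\bf k}A\chi
+\sum_iv(k_i)1_{|k_i|<\Lambda}\,a_{{\bf k}\setminus i}\chi,\\
L_{\bf k}=h\Big(P_0-\sum_ik_i\Big)+\sum_i\omega(k_i)-\cE(P_0).\nonumber
\end{gather}
It holds for almost every ${\bf k}$ when $\chi$ is in the domain of all powers
of $A$. Here one uses the standard fact that, for massive bosons with an
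ultraviolet cutoff, $\dG(1)^m(A+1)^{-m}$ is bounded for every $m$
\cite{Frohlich,DG}. By (\ref{landau}),
\begin{equation}
\label{Lbound}
L_{\bf k}\ge\frac{4\kappa}{c}\sum_i\omega(k_i)\ge4\kappa\sigma\qquad(n\ge1).
\end{equation}

{\it Upper bound on low-energy states.} For $\chi\in\mathcal L$ we claim that
\begin{equation}
\label{upper}
\|a_{\bf k}\chi\|\le\|\chi\|\,G({\bf k})\prod_i1_{|k_i|<\Lambda},\qquad
G({\bf k})=\prod_i\frac{c\,v(k_i)}{2\kappa\,\omega(k_i)} .
\end{equation}
This is trivial for $n=0$. For $n\ge1$, iterating (\ref{pull}) gives
\begin{equation}
a_{\bf k}\chi=\sum_{m\ge0}L_{\bf k}^{-m-1}
\sum_iv(k_i)1_{|k_i|<\Lambda}\,a_{{\bf k}\setminus i}A^m\chi .
\end{equation}
The remainder after $m$ steps is $O(2^{-m})$ in $L^2(d{\bf k})$, because
$A^m\chi\in\mathcal L$ has norm at most $(2\kappa\sigma)^m\|\chi\|$. Insert the
bound for $n-1$ and use (\ref{Lbound}). The sum over $m$ contributes a factor
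two, and
$\sum_iv(k_i)G({\bf k}\setminus i)=(2\kappa/c)G({\bf k})\sum_i\omega(k_i)$. This
proves (\ref{upper}). Since $B<\infty$, the function $G$ is square integrable
over all configurations, with no cutoffs.

{\it Lower bound on the resolvent.} Let $R=(A+1)^{-1}$ and $u=R\Omega\ge0$. For
$n\ge1$ and $\sigma<|k_i|<\Lambda$, Eq.~(\ref{pull}) reads
$(L_{\bf k}+1)a_{\bf k}u=\sum_iv(k_i)a_{{\bf k}\setminus i}u$. By positivity we
get a lower bound by keeping only the vacuum component of the right side.
Equation (\ref{vac}) and $\cE(P_0)\ge\cE(0)$ then give
\begin{equation}
u({\bf k})\ge\rho({\bf k})\sum_iv(k_i)u({\bf k}\setminus i),\qquad
\rho({\bf k})=\frac{e^{-B}}{1+\sum_i\omega(k_i)+\frac12(P_0-\sum_ik_i)^2},
\end{equation}
and also $u(\emptyset)\ge\rho(\emptyset)$. Define $\Xi$ by the same recursion
with equality signs and no cutoffs. Then $\Xi>0$ almost everywhere, and
$u\ge\Xi$ whenever all $\sigma<|k_i|<\Lambda$.

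{\it Comparison of the two bounds.} By dominated convergence there is $\beta>0$
with $\int_{\{\Xi<\beta G\}}G^2\le\frac12$. This number does not depend on the
cutoffs. For a unit vector $\chi\in\mathcal L$, Eq.~(\ref{upper}) gives
\begin{equation}
1=\int|\chi|^2\le\tfrac12+\beta^{-1}\int\Xi\,|\chi|
\le\tfrac12+\beta^{-1}\langle\Omega,R|\chi|\rangle .
\end{equation}
Since $0\le R\le1$ and $R$ preserves positivity,
\begin{equation}
\big\|(1-R)|\chi|\big\|^2\le\langle|\chi|,(1-R)|\chi|\rangle
\le\langle\chi,(1-R)\chi\rangle\le2\kappa\sigma .
\end{equation}
For small $\sigma$ these two inequalities imply
\begin{equation}
\label{overlap}
|\langle\Omega,\chi\rangle|\ge\beta/2-\sqrt{2\kappa\sigma}\ge\beta/4 .
\end{equation}
Thus $\mathcal L$ is one-dimensional. We conclude that {\it for all small
$\sigma>0$ and all large $\Lambda$, $\cE(P_0)$ is a simple eigenvalue of
$h(P_0)$, separated from the rest of the spectrum by at least $2\kappa\sigma$.}
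The thresholds for $\sigma$ and $\Lambda$ are independent of each other.

\section{Removal of the infrared cutoff at complex parameters}
\label{ir}

We keep $g$ fixed and let $\zeta=(c,P)\in\mathbb C^4$ vary near the subsonic
point, now denoted by $\zeta_0=(c_0,P_0)$. The quantities $\theta$, $\kappa$,
$\eta$, $\cE(p)$ and $A$ refer to $c_0$. For real $q$ we write
$\zeta-q=(c,P-q)$. Let $h_n(\zeta)$ be the Hamiltonian with infrared cutoff
$\sigma_n=2^{-n}\sigma$ and a large finite $\Lambda$, with $\omega$ and $v$
continued analytically in $c$. The field operator is infinitesimally bounded by
the free part. So the $h_n(\zeta)$ are m-sectorial operators on a fixed domain
and form a holomorphic family of type (A) \cite{Kato}.

\subsection{Perturbation of an isolated eigenvalue}

For $b>0$ put $d_b(w)=\max\{\re w,\min(|w|,b)\}$. This function is 1-Lipschitz
in $w$ and nondecreasing in $b$, and it equals $|w|$ for $|w|\le b$. We say that
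a closed operator $T$ has {\it type} $(E,b,K)$ if its only spectrum in the
half-plane $\re(E-z)\ge-b$ is the algebraically simple eigenvalue $E$, and if in
that half-plane
\begin{equation}
\|(T-z)^{-1}\|\le K/d_b(E-z).
\end{equation}
The eigenprojection then has norm at most $K$.

Let $T_t$, $0\le t\le1$, be continuous in the norm resolvent sense, with $T_0$
of type $(E,2b,K)$. Suppose that, for some $0<\tau\le b/2$ and all $t$,
\begin{equation}
\label{hyp}
\|(T_t-z)^{-1}\|\le\frac{K'}{d_{2b}(E-z)}\qquad
\text{if }\re(E-z)\ge-2b\text{ and }|E-z|\ge\tau .
\end{equation}
Then
\begin{equation}
\label{rule}
T_1\text{ has type }\Big(E',\,b,\,\frac{K'}{1-\tau/b}\Big)
\text{ with }|E'-E|<\tau .
\end{equation}
To see this, note that the Riesz projection for the circle $|z-E|=\tau$ has rank
one for all $t$, by continuity. This defines $E'$. If $\re(E'-z)\ge-b$ and
$|E'-z|\ge b$, then (\ref{hyp}) applies and
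$d_{2b}(E-z)\ge d_b(E'-z)-\tau\ge(1-\tau/b)d_b(E'-z)$. In the disc $|E'-z|<b$
the required bound follows from the maximum principle for
$(E'-z)(T_1-z)^{-1}$.

\subsection{The first scale}

Put $b_n=\kappa\sigma_n/4$. We shall construct balls
$\mathcal D_n=\{|\zeta-\zeta_0|<r_n\}$ and holomorphic functions $\cE_n$ on them
such that, for $\zeta\in\mathcal D_n$:
\begin{itemize}
\item[(I$_n$)] $h_n(\zeta)$ has type $(\cE_n(\zeta),b_n,K_n)$.
\item[(II$_n$)] For all real $q$ and $s>0$, one has
$\|(h_n(\zeta-q)-z)^{-1}\|\le K_n/s$ whenever
$\re z\le\re\cE_n(\zeta)-\theta_n|q|-s$.
\end{itemize}
The second property replaces Landau's criterion at complex parameters. The
numbers $r_n$, $\theta_n$, $K_n$ will not depend on $\Lambda$.

For $c$ near $c_0$, the explicit formulas give
$|\omega_c-\omega_{c_0}|\le C|c-c_0|\eta$ and
$|v_c-v_{c_0}|\le C|c-c_0|\,\eta\,v_{c_0}/\omega_{c_0}$. In particular,
$\|\eta^{-1/2}(v_c-v_{c_0})\|\le C|c-c_0|$. For a unit vector $\varphi$ we have
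$|\langle\phi(f)\rangle_\varphi|\le
2\|\eta^{-1/2}f\|\langle\dG(\eta)\rangle_\varphi^{1/2}$. So (\ref{forms})
implies, uniformly in real $q$,
\begin{equation}
\label{pert}
\big|\langle h_0(\zeta-q)-h_0(\zeta_0-q)\rangle_\varphi\big|
\le C|\zeta-\zeta_0|\,\langle h_0(\zeta_0-q)-\cE(0)+1\rangle_\varphi .
\end{equation}
This bound is uniform in $\Lambda$, which is why we vary $c$ and keep $g$ fixed.

At $q=0$ it shows that $W=h_0(\zeta)-h_0(\zeta_0)$ obeys
$\|(A+1)^{-1/2}W(A+1)^{-1/2}\|\le C_1|\zeta-\zeta_0|$. By Sec.~\ref{gap}, $A$
has a gap of at least $8b_0$. For $\re w\ge-2b_0$ and small $\sigma$, the
spectral theorem gives
\begin{equation}
\|(A+w)^{-1}\|\le\frac1{d_{2b_0}(w)},\qquad
\|(A+1)(A+w)^{-1}\|\le\frac1{\min(|w|,b_0)} .
\end{equation}
Let $|\zeta-\zeta_0|<\lambda\sigma$, where
$\lambda\le\min\{\frac14,\kappa/(16C_1)\}$, and put
$\tau=2C_1|\zeta-\zeta_0|\le b_0/2$. For $|w|\ge\tau$ the operator
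$|A+w|^{-1/2}W|A+w|^{-1/2}$ has norm at most $\frac12$. The Neumann series then
gives (\ref{hyp}) with $K'=2$ along the segment from $\zeta_0$ to $\zeta$. By
(\ref{rule}), property (I$_0$) holds with $K_0=4$ on the ball of radius
$\lambda\sigma$, and
\begin{equation}
\label{lip}
|\cE_0(\zeta)-\cE(P_0)|\le2C_1|\zeta-\zeta_0| .
\end{equation}
Here and at later scales, holomorphy of the eigenvalue and of its projection
follows from analytic perturbation theory \cite{Kato}.

We prove (II$_0$) on the smaller ball of radius $r_0=\lambda^3\sigma$, with
$\theta_0=\theta+\kappa$. Suppose first that $|q|\le\lambda^2\sigma$. By
(\ref{lip}) and Cauchy's estimate, the gradient of $\cE_0$ varies by at most
$C\lambda$ within a distance $2\lambda^2\sigma$ of $\zeta_0$. By (\ref{landau}),
$|\nabla_P\cE_0(\zeta_0)|\le\theta$. Hence
$|\cE_0(\zeta-q)-\cE_0(\zeta)|\le(\theta+C\lambda)|q|$, and we can use (I$_0$)
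at the point $\zeta-q$.

Suppose next that $|q|>\lambda^2\sigma$. For a unit vector $\varphi$, the number
$x=\langle h_0(\zeta_0-q)\rangle_\varphi$ is at least $\cE(P_0)-\theta|q|$. By
(\ref{pert}),
$\re\langle h_0(\zeta-q)\rangle_\varphi\ge x-Cr_0(x-\cE(0)+1)$, and the right
side increases with $x$. With (\ref{concave}) and (\ref{lip}) we obtain
\begin{equation}
\re\langle h_0(\zeta-q)\rangle_\varphi\ge\re\cE_0(\zeta)-\theta|q|-Cr_0
\ge\re\cE_0(\zeta)-(\theta+C\lambda)|q| .
\end{equation}
This bound on the numerical range of an m-sectorial operator gives the resolvent
estimate. We now fix $\lambda$, independently of $\sigma$ and $\Lambda$, so that
$C\lambda\le\kappa$ in both cases. Then (II$_0$) holds.

\subsection{Adding one momentum shell}

Let $v_n$ be the restriction of $v$ to the shell $\sigma_{n+1}<|k|\le\sigma_n$.
Since $|v|^2\le C|k|$, we have $\|v_n\|\le C_2\sigma_n^2$. Set
\begin{gather}
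\tau_n=\sigma_n^{3/2},\qquad\delta_n=\sigma_n^{5/4},\qquad
\epsilon_n=24C_2\sigma_n^{1/2},\nonumber\\
r_{n+1}=r_n-2\delta_n,\qquad
\theta_{n+1}=\theta_n+\frac{2\tau_n}{\delta_n},\qquad
K_{n+1}=\frac{K_n}{(1-\epsilon_n)(1-\tau_n/b_{n+1})}.
\end{gather}
We have $\sum\delta_n=O(\sigma^{5/4})$, $\sum\tau_n/\delta_n=O(\sigma^{1/4})$
and $\sum(\epsilon_n+\tau_n/b_{n+1})=O(\sigma^{1/2})$, while
$r_0=\lambda^3\sigma$. We can therefore fix $\sigma$, independently of
$\Lambda$, so that for all $n$
\begin{equation}
r_n>r_0/2,\qquad\theta_n\le c_0-2\kappa,\qquad\tau_n\le b_{n+1}/2,\qquad
\epsilon_n\le\tfrac12,\qquad K_n\le8 .
\end{equation}
We also require $|c-c_0|<\kappa$ and $\re\omega(k)\ge(c_0-\kappa)|k|$ on
$\mathcal D_0$.

Assume (I$_n$) and (II$_n$). Let $N$, $Q$ and $H_s$ now be the number, momentum
and energy of the excitations in the shell. For $\zeta\in\mathcal D_n$ consider
\begin{equation}
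T_t=h_n(\zeta-Q)+H_s-t\phi(v_n),\qquad T_1=h_{n+1}(\zeta).
\end{equation}
The operator $T_0$ is a direct integral over configurations of the shell, and
each configuration satisfies
\begin{equation}
\label{shell}
\re H_s-\theta_n|Q|\ge\kappa\sigma_{n+1}N=2b_nN .
\end{equation}
Let $w=\cE_n(\zeta)-z$ with $\re w\ge-b_n$. For $N=0$ the resolvent of $T_0$ is
controlled by (I$_n$). For $N\ge1$, property (II$_n$) and (\ref{shell}) bound it
by $K_n/(\re w+2b_nN)\le K_n/\max(\re w,b_nN)$. Thus $T_0$ has type
$(\cE_n(\zeta),b_n,K_n)$. Since $\|\phi(v_n)(N+1)^{-1/2}\|\le2\|v_n\|$, we also
get
\begin{equation}
\label{neumann}
\|\phi(v_n)(T_0-z)^{-1}\|\le\frac{3K_n\|v_n\|}{\min(|w|,b_n)} .
\end{equation}
For $|w|\ge\tau_n$ this is at most $\epsilon_n$. So (\ref{hyp}) holds with
$b=b_{n+1}$, $\tau=\tau_n$ and $K'=K_n/(1-\epsilon_n)$. By (\ref{rule}),
property (I$_{n+1}$) holds on all of $\mathcal D_n$.

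Let $\Pi_n(\zeta)$ be the eigenprojection of $h_n(\zeta)$, tensored with the
vacuum projection of the modes below $\sigma_n$. On the circle $|w|=b_n$ the
right side of (\ref{neumann}) is $O(\sigma_n)$. Integrating the resolvent
identity over this circle gives the second of the bounds
\begin{equation}
\label{steps}
|\cE_{n+1}-\cE_n|<\tau_n,\qquad\|\Pi_{n+1}-\Pi_n\|\le C\sigma_n
\qquad\text{on }\mathcal D_n ,
\end{equation}
and the first is part of (\ref{rule}).

It remains to prove (II$_{n+1}$) for $\zeta\in\mathcal D_{n+1}$. If
$|q|\le\delta_n$, the segment from $\zeta$ to $\zeta-q$ stays at a distance of
at least $\delta_n$ from the boundary of $\mathcal D_n$. The number
$\cE_n(\zeta-q)$ belongs to the spectrum of $h_n(\zeta-q)$, so (II$_n$) forces
$\re\cE_n(\zeta-q)\ge\re\cE_n(\zeta)-\theta_n|q|$. Cauchy's estimate for
$\cE_{n+1}-\cE_n$ then gives
\begin{equation}
\re\cE_{n+1}(\zeta-q)\ge\re\cE_{n+1}(\zeta)-(\theta_n+\tau_n/\delta_n)|q| .
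\end{equation}
Property (I$_{n+1}$) at $\zeta-q$ now yields the required bound.

If $|q|>\delta_n$, the condition on $z$ in (II$_{n+1}$) implies
$\re z\le\re\cE_n(\zeta)-\theta_n|q|-s-\tau_n$. By (II$_n$) and (\ref{shell}),
the resolvent of $h_n(\zeta-q-Q)+H_s$ at $z$ is at most
$K_n/(s+\tau_n+2b_nN)$ on the sector with $N$ excitations. Its product with
$\phi(v_n)$ has norm at most $2K_n\|v_n\|/\tau_n\le\epsilon_n$. The Neumann
series bounds the resolvent of $h_{n+1}(\zeta-q)$ by
$K_n/[(1-\epsilon_n)s]\le K_{n+1}/s$. This completes the induction.

By (\ref{steps}), $\cE_n$ and $\Pi_n$ converge uniformly on the ball
$\mathcal D=\{|\zeta-\zeta_0|<r_0/2\}$. For real $\zeta$, the number
$\cE_n(\zeta)$ is the bottom of the spectrum of $h_n(\zeta)$. At any real
momentum this bottom tends to $E_\Lambda$ as $n\to\infty$, because vectors with
no excitations near $k=0$ form a core. We have thus shown that {\it $E_\Lambda$
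extends holomorphically to a ball $\mathcal D$ that does not depend on
$\Lambda$, and $E_\Lambda(\zeta)-E_\Lambda(\zeta_0)$ is bounded there uniformly
in $\Lambda$.} The limit $\Pi_\Lambda=\lim\Pi_n$ is holomorphic and has norm at
most $8$. For real $\zeta$ it is an orthogonal projection of rank one. Its range
is spanned by a norm limit of a minimizing sequence, and hence by a ground state
$\psi_\Lambda$ of $H_\Lambda$.

\section{Energy and effective mass of the impurity}

\subsection{Analyticity}
\label{uv}

We first let $\Lambda\to\infty$ at the point $\zeta_0$. Let $J_n$ project onto
states with no excitations below $\sigma_n$, so that $J_n\to1$ strongly.
Equations (\ref{soft}) and (\ref{landau}), together with the gap at the cutoff
$\sigma_n$, give
$H_\Lambda-E_\Lambda\ge b_n(J_n-\Pi_n)-C\sigma_n^3$. With (\ref{steps}) this
becomes
\begin{equation}
\label{unique}
\langle\varphi,\Pi_\Lambda\varphi\rangle\ge\|J_n\varphi\|^2
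-C\sigma_n\|\varphi\|^2
-b_n^{-1}\langle\varphi,(H_\Lambda-E_\Lambda)\varphi\rangle .
\end{equation}
Letting $n\to\infty$ shows that $\psi_\Lambda$ is the only ground state of
$H_\Lambda$.

By (\ref{overlap}), $|\langle\Omega,\psi_\Lambda\rangle|\ge\beta/4$. A weak
limit point of $\psi_\Lambda$ therefore has nonzero vacuum component. By norm
resolvent convergence it is a ground state of $H(P_0)$.

Now let $\psi$ be any normalized ground state of $H(P_0)$, and put
$\varphi=(H_\Lambda-E_\Lambda+1)^{-1}\psi$. As $\Lambda\to\infty$ we have
$\varphi\to\psi$ and $(H_\Lambda-E_\Lambda)\varphi=\psi-\varphi\to0$. Taking
first $\Lambda\to\infty$ and then $n\to\infty$ in (\ref{unique}), we find
$\langle\psi,\Pi_\Lambda\psi\rangle\to1$. Since $\Pi_\Lambda$ has rank one, it
converges in norm to the projection onto $\psi$. Hence the ground state is
unique, $Z>0$, and $\langle\Omega,\Pi_\Lambda\Omega\rangle\to Z$.

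For real $\zeta\in\mathcal D$, passing to the limits $n\to\infty$ and
$\Lambda\to\infty$ in (II$_n$) gives $V\le c_0-2\kappa<c$. All these points are
therefore subsonic, and the preceding conclusions apply to each of them. By
(\ref{counter}), we also have there
\begin{equation}
E_\Lambda(\zeta)-E_\Lambda(\zeta_0)\to
E(\zeta)-E(\zeta_0)+\nu_1g^2(c-c_0)+\nu_2g^4\ln(c/c_0).
\end{equation}
So the functions $E_\Lambda(\zeta)-E_\Lambda(\zeta_0)$ and
$\langle\Omega,\Pi_\Lambda(\zeta)\Omega\rangle$ are holomorphic and uniformly
bounded on $\mathcal D$, and they converge at its real points. By Vitali's
theorem they converge locally uniformly, with all derivatives. Thus $E$ and $Z$
are analytic in $(c,P)$ at any fixed coupling $g_0$. Finally, (\ref{scaling})
with $\ell=g^2/g_0^2$ gives
\begin{equation}
E(g,c,P)=\ell^2E(g_0,c/\ell,P/\ell),\qquad Z(g,c,P)=Z(g_0,c/\ell,P/\ell),
\end{equation}
and it leaves $V/c$ unchanged. Openness and joint analyticity in $(g,c,P)$
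follow. The Theorem is proved.

\subsection{Effective mass and critical momentum}

The point $P=0$ is always subsonic. Hence $1/M^*=\partial_{P_1}^2E(0)$ exists,
is analytic in $g>0$, and is the limit of the same quantity with a cutoff. We
now bound it on both sides.

In (\ref{fk}) with $\sigma=0$, shift the path by $X_t\to X_t+iyt$, where $y$ is
real and $|y|<c$. This is the Cameron-Martin formula continued to an imaginary
drift, which is allowed because at finite $\Lambda$ the formula is entire in the
drift. The shift produces a factor of modulus $e^{-T(P\cdot y-y^2/2)}$. It
increases $\re S_T$ by at most
\begin{equation}
T\int dk\,v^2\int_0^\infty e^{-\omega t}[\cosh(t\,k\cdot y)-1]\,dt
\le\frac{T(M_+-1)\,y^2}{2(1-y^2/c^2)},
\end{equation}
where
\begin{equation}
M_+=1+\frac23\int\frac{k^2v^2}{\omega^3}\,dk=1+\frac\pi3m_BB .
\end{equation}
For small $P$ and large $\Lambda$ the ground state overlaps $\Omega$, so the
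left side of (\ref{fk}) has decay rate $E_\Lambda(P)$. Choosing $y=P/M_+$ gives
$E(P)-E(0)\ge P^2/(2M_+)-O(P^4)$. Hence $M^*\le M_+$.

For the opposite bound we use the ground state $\psi_\Lambda$ at $P=0$, which is
nonnegative and unique, and therefore even under $k\to-k$. Let $P=(p,0,0)$ with
$p>0$, and displace the field by $a_k\to a_k+f(k)$, where
\begin{equation}
f=t\,\frac{k_1v}{\omega^2}\,1_{|k|<xc},\qquad0<x\le1,\qquad
I=\int_{|k|<xc}\frac{k_1^2v^2}{\omega^3}\,dk
\ge\frac{4\pi g^2x^3}{9c(1+\xi^2)^2}.
\end{equation}
Terms that are odd under $k\to-k$ have zero expectation, and
$\int\omega f^2dk=t^2I$. The variational principle gives
\begin{equation}
\label{trial}
E_\Lambda(P)-E_\Lambda(0)\le
\tfrac12\sum_{j=1}^3\big\|(P_j-\phi(k_jf))\psi_\Lambda\big\|^2+t^2I .
\end{equation}
The pull-through formula reads $a_k\psi_\Lambda=v(k)R_k\psi_\Lambda$, with
$R_k=(H_\Lambda(-k)-E_\Lambda(0)+\omega(k))^{-1}$. Here $0\le\omega R_k\le1$ by
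(\ref{gross}), and $\langle R_k\rangle\ge(\omega+k^2/2)^{-1}$ by Jensen's
inequality. So $\tilde a_k=a_k-v/\omega$ satisfies, for $|k|<xc$,
\begin{equation}
\|\tilde a_k\psi_\Lambda\|^2\le\frac{v^2}{\omega^2}\langle1-\omega R_k\rangle
\le\frac x2\,\frac{v^2}{\omega^2}.
\end{equation}
We have $\phi(k_jf)=2tI\delta_{j1}+\tilde a(k_jf)+\tilde a^*(k_jf)$. The last
bound gives $\|\tilde a(k_jf)\psi_\Lambda\|^2\le xt^2I^2/2$, and also
$\sum_j\|k_jf\|^2\le xt^2I$. We use
$\|(\tilde a+\tilde a^*)(F)\psi_\Lambda\|^2\le
4\|\tilde a(F)\psi_\Lambda\|^2+2\|F\|^2$ and choose $2tI=p$. Then
\begin{equation}
\label{mlow}
E(P)-E(0)\le\Big(\frac{3x}4+\frac{1+x}{4I}\Big)P^2 .
\end{equation}
For $\alpha\ge1$ and $x=\alpha^{-1/4}$, the bracket is $O(\alpha^{-1/4})$.

For arbitrary $\alpha>0$ we may instead take $x=1$. Then
$\omega\langle R_k\rangle\ge2/3$, so $\langle\phi(k_1f)\rangle\ge tI$ for $t>0$.
The right side of (\ref{trial}) is at most $p^2/2-ptI+Ct^2$. With $t$ a small
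multiple of $p$, this is at most a fixed fraction, less than one, of $p^2/2$.

Together these estimates give a number $M_-(\alpha)$ such that
$E(P)-E(0)\le P^2/(2M_-)$ for all $P$, and
\begin{equation}
\label{mass}
1<M_-\le M^*\le1+\frac\pi3m_B(1+m_B)^2\alpha,\qquad
M_-\ge\gamma\,\alpha^{1/4},
\end{equation}
where $\gamma>0$ depends only on $m_B$. In particular, {\it the effective mass
is finite and analytic for every $\alpha>0$, and it is the limit of the masses
with a cutoff.} For models with regular form factors, a lower bound of order
$\alpha^{1/4}$ was obtained in Ref.~\cite{MS}. A linear lower bound and the
analogue of $M^*\le M_+$ were obtained for a class of regular models in
Ref.~\cite{Polzer}.

By (\ref{velocity}), every momentum with $|P|<c\sqrt{M_-}$ is subsonic. The
critical momentum $P_c$, up to which a ground state exists, therefore satisfies
\begin{equation}
P_c\ge c\sqrt{M_-}>c,\qquad P_c\ge\sqrt\gamma\,\alpha^{1/8}c .
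\end{equation}
This improves the bound $P_c\ge c$ of Ref.~\cite{HL} at every nonzero coupling,
and it proves that $P_c\to\infty$ as $\alpha\to\infty$.

\subsection{Strong coupling}

The function $v^2e^{-\omega t}$ decreases with $c$. Equations (\ref{fk}) and
(\ref{gross}) thus give, at $P=0$,
\begin{equation}
|E_\Lambda(c)-E_\Lambda(c')|\le g^2\int
\Big|\frac1{c^2+\xi^2k^2}-\frac1{c'^2+\xi^2k^2}\Big|\,dk
=\frac{2\pi^2g^2}{\xi^3}|c-c'| .
\end{equation}
By (\ref{counter}), the function $E(1,c,0)+\nu_2\ln c$ is Lipschitz on
$(0,\infty)$. It has a limit $\nu_3$ as $c\to0$. Using (\ref{scaling}) with
$\ell=g^2$, we find
\begin{equation}
\label{strong}
E(g,c,0)=\nu_2\,g^4\ln(g^2/c)+\nu_3\,g^4+O(g^2c).
\end{equation}
The renormalized energy thus grows like $+\alpha^2\ln\alpha$. Any other
admissible counterterm that is quadratic in $\alpha$ gives the same leading
term.

The variational energy of Ref.~\cite{NO} behaves like $-\alpha^2$. Only the
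linear divergence is subtracted there, and with that subtraction the exact
energy tends to $-\infty$ at every $\alpha>0$ \cite{Grusdt,L}. The coupling at
which the variational energy changes sign therefore does not mark a change in
the exact ground state.

\section{Correlation function of the impurity}

In the ground state $\psi$ at $P=0$, the impurity carries the momentum $-P_f$.
Its reduced density matrix, normalized to one on the diagonal, is
\begin{equation}
\mathcal C(x)=\langle\psi,e^{ix\cdot P_f}\psi\rangle .
\end{equation}
This is the ground state form of the correlation function of Ref.~\cite{NO}. On
each sector with at least one excitation, the distribution of $P_f$ is
absolutely continuous. By the Riemann-Lebesgue lemma, only the vacuum
contributes as $|x|\to\infty$. To bound its weight, multiply (\ref{vac}) at
$p=\sigma=0$ by $\mu$, let $\mu\to0$, and then let $\Lambda\to\infty$. The
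result is
\begin{equation}
\lim_{|x|\to\infty}\mathcal C(x)=Z\ge e^{-\alpha(1+m_B)^2}>0 .
\end{equation}
The corresponding bound on $Z$ for regular models appears in
Ref.~\cite{Polzer}. By the Theorem, the limit is analytic in $\alpha>0$. The
ratio $\int x^2\mathcal C\,dx/\int\mathcal C\,dx$, which defines the squared
localization radius in Ref.~\cite{NO}, grows like $3R^2/5$ when the integrals
are taken over a ball of radius $R$. The exact radius is thus infinite at every
coupling.

Localization can also be understood as the existence of a normalizable ground
state of the full Hamiltonian $\int^\oplus H(P)\,dP$ \cite{LMM}. Such a state
would require $E(P)=E(0)$ on a set of positive measure. By (\ref{velocity}),
every point of this set is subsonic. The continuous function
$p\mapsto E(p,0,0)-E(0)$ is therefore analytic near each of its zeros, and the
accumulation points of its zeros form an open and closed subset of the line.
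This subset does not contain $p=0$, because $M^*<\infty$, so it is empty. Since
$E$ is radial, its minimizers form a null set. Hence {\it the full Hamiltonian
has no normalizable ground state at any coupling.}

\section{Conclusion}

We have shown that the three-dimensional Bogoliubov-Fr\"ohlich model has no
self-localization transition. The energy, the effective mass and the
quasiparticle weight of the impurity at rest are analytic at every nonzero
coupling, and the impurity stays coherent over arbitrarily large distances. The
mass and the critical momentum grow without bound as the coupling increases, so
a steep crossover to a heavy polaron is compatible with these results.

The bounds (\ref{mass}) do not determine the growth rate of the mass, and we do
not expect the exponent $1/4$ to be sharp. The Theorem says nothing at or beyond
the Landau threshold $V=c$. All statements concern the Hamiltonian (\ref{ham}).
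The terms quadratic in the excitations, which it omits, matter in a real gas at
strong coupling and are not covered by our argument.

\end{document}
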